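\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{nota}{Notation}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bp}{\mathbf p}
\newcommand{\bk}{\mathbf k}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bU}{\mathbf U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
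\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\fD}{\mathfrak D}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}

\title{Semi-classical limit of the massive Klein-Gordon-Maxwell system\\ toward the relativistic Vlasov-Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that mixed states of the massive Klein-Gordon-Maxwell equations converge in the semi-classical limit to solutions of the three-dimensional relativistic Vlasov-Maxwell system for particles and antiparticles. There is no cutoff, no smallness and no monokinetic assumption, and the convergence lasts as long as the classical solution exists. The occupation numbers are assumed to be $O(\eps^3)$, and we show that the result fails if this bound is relaxed by any diverging factor. The proof combines a selection of the modes that do not concentrate, a gauge invariant averaging lemma, and a weak-strong uniqueness theorem for Vlasov-Maxwell. In the monokinetic case, we also remove the decay assumption from Salvi's theorem and obtain rates of convergence.
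\end{abstract}

\tableofcontents

\section{Introduction}

We study the limit $\eps\to0$ of the massive Klein-Gordon-Maxwell (mKGM) equations on the Minkowski spacetime $\R^{1+3}$,
\begin{equation}\label{KGM}
\begin{cases}
\partial_\alpha (F^\eps)^{\alpha\beta}=(\bJ^\eps)^\beta:=\Im\langle(\bD^\eps)^\beta\Phi^\eps,\Phi^\eps\rangle,\\
(\bD^\eps)^\alpha\bD^\eps_\alpha\Phi^\eps=\Phi^\eps,
\end{cases}
\qquad F^\eps=d\bA^\eps,\qquad \bD^\eps_\alpha=\eps\partial_\alpha+i\bA^\eps_\alpha .
\end{equation}
Here $\eps$ stands for the Planck constant, $\Phi^\eps$ takes its values in $\C^N$, and $\langle z,z'\rangle=\sum_jz_j\overline{z'_j}$. The case $N=1$ is that of a pure state. For a mixed state, $N$ is finite and depends on $\eps$. The expected limit is the relativistic Vlasov-Maxwell (RVM) system
\begin{equation}\label{RVM}
\begin{cases}
\partial_tf_\sigma+v\cdot\nabla_xf_\sigma+\sigma(E+v\times B)\cdot\nabla_pf_\sigma=0,\qquad\sigma=\pm,\\
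\partial_tE=\nabla\times B-j[f],\qquad \partial_tB=-\nabla\times E,\\
\nabla\cdot E=\sum_\sigma\sigma\int f_\sigma\,dp,\qquad\nabla\cdot B=0,
\end{cases}
\end{equation}
where $\omega=\sqrt{1+|p|^2}$, $v=p/\omega$ and $j[f]=\sum_\sigma\sigma\int vf_\sigma\,dp$. The functions $f_+$ and $f_-$ are the phase space densities of particles and antiparticles.

The closest earlier result is due to Salvi \cite{Sa}. It concerns monokinetic data, for which \eqref{RVM} reduces to the relativistic Euler-Maxwell system, and it holds while the fluid remains smooth. The passage from \eqref{KGM} to \eqref{RVM} beyond the monokinetic case is listed as open in the conclusion of \cite{Sa}. It is the subject of this paper.

For electrostatic interactions, the kinetic limit of mixed states goes back to Lions and Paul \cite{LP} and to Markowich and Mauser \cite{MM}; see \cite{LaS} for strong convergence. Less is known when the full Maxwell field is present. Leopold and Saffirio \cite{LeS} derive a regularized Vlasov-Maxwell system for extended charges. The Dirac equation in an external field is treated in \cite{GLMMS,GM3}, and a simultaneous non-relativistic limit of Dirac-Maxwell in \cite{MS}. Ben Porat \cite{BP} proves the monokinetic limit of Maxwell-Schr\"odinger. Both \cite{GLMMS} and \cite{BP} describe the derivation of Vlasov-Maxwell from a self-consistent quantum model as an open problem. As far as we know, Theorem \ref{main} is the first such derivation without regularization for non-monokinetic data.

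\subsection{Physical context}

\begin{nota}
The metric is $\mathrm{diag}(-1,1,1,1)$. Four-vectors are in bold: $\bx=(t,x)$, $\by=(y^0,y)$. We identify $F$ with $(E,B)$ through $F_{0i}=E_i$ and $F_{ij}=-\epsilon_{ijk}B_k$. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\R^3)$, and $\iint$ is the integral in $(x,p)$ unless the variables are displayed. We omit the index $\eps$ on $\Phi,\bA,\bD$. Constants never depend on $\eps$ or $N$. In any dimension, $\psi_0$ is a smooth cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$.
\end{nota}

\begin{nota}
A function $u\in L^2(\R^3;\C^N)$ is also viewed as the operator $c\mapsto uc=\sum_jc_ju_j$ from $\C^N$ to $L^2(\R^3)$. Its Hilbert-Schmidt norm is $\|u\|$ and its operator norm is $\|u\|_\op$. If $\Pi$ is an orthogonal projector of $\C^N$, then $u\Pi$ is again a $\C^N$-valued function, and $\langle u,w\rangle=\langle u\Pi,w\Pi\rangle+\langle u\Pi^\perp,w\Pi^\perp\rangle$ pointwise.
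\end{nota}

The conserved energy of \eqref{KGM} is
\[
\cE^\eps=\cK[\Phi]+\tfrac12\|F^\eps\|^2,\qquad \cK[u]=\tfrac12\|u\|^2+\tfrac12\sum_{\alpha=0}^3\|\bD_\alpha u\|^2 .
\]
Let $\cG[u](t)$ be the Hermitian matrix defined by $c^*\cG[u]c=\cK[uc]$. Its trace is $\cK[u]$, and its eigenvalues are the occupation numbers of the modes, weighted by their energies. A bounded region of phase space carries about $\eps^{-3}$ modes. Occupation numbers of size $\eps^3$ are therefore the quantum counterpart of a bounded phase space density.

We use a version of the gauge invariant Wigner function of \cite{St,VGE}. Set
\[
\tau_{\by}u(\bx)=\exp\Big(i\int_0^1y^\alpha\bA_\alpha(\bx+s\eps\by)\,ds\Big)u(\bx+\eps\by),\qquad \tau_y=\tau_{(0,y)},
\]
\[
Q[u,w](\bx,\by)=\langle\tau_\by u(\bx),w(\bx)\rangle,\qquad \cJ_\alpha[u]=\frac1{2i}\big(Q[\bD_\alpha u,u]-Q[u,\bD_\alpha u]\big).
\]
At $\by=0$, $Q[\Phi,\Phi]$ is the density $\rho^\eps=|\Phi|^2$ and $\cJ[\Phi]$ is the current $\bJ^\eps$. The Wigner function of the charge is
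\[
W[u](t,x,p)=(2\pi)^{-3}\int_{\R^3}e^{-ip\cdot y}\cJ^0[u](\bx,(0,y))\,dy .
\]
For $\psi\in C_c^\infty(\R^6)$ we have $|\iint\psi W[u]|\le C_\psi\cK[u]$. We write $\Phi=(\Phi_+,\Phi_-)\in\C^{N_+}\times\C^{N_-}$, where the two groups of components initially describe particles and antiparticles. Either group may be empty. We put
\[
f^\eps_\sigma(t,x,p)=\sigma W[\Phi_\sigma](t,x,\sigma p).
\]

\subsection{Assumptions on the initial data}

As in \cite{Sa}, we work in the temporal gauge $\bA_0=0$. The data are
\[
(\Phi,A,\bD_0\Phi,E^\eps)|_{t=0}=(\varphi^\eps,\mathscr A^\eps,\pi^\eps,\mathscr E^\eps)\in H^5\times H^5\times H^4\times H^4,\qquad \nabla\cdot\mathscr E^\eps=\Im\langle\varphi^\eps,\pi^\eps\rangle .
\]
No uniform bound on these Sobolev norms is required. System \eqref{KGM} is a Yang-Mills-Higgs system for the group $U(1)$ acting on $\C^N$. By the theorem of Eardley and Moncrief \cite{EM}, such data generate a unique global solution, which keeps their regularity and propagates at speed at most one. These are the solutions we consider.

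\begin{defi}
A classical solution of \eqref{RVM} on $[0,T]$ is a $C^1$ solution such that $f_\pm\ge0$ have compact support, $F\in C([0,T];L^2)$, and $F$ and $\nabla_xF$ are bounded.
\end{defi}

Smooth compactly supported data satisfying the constraints generate such a solution for a short time, and it persists while the momenta remain bounded \cite{GS}.

\begin{defi}\label{wp}
A family of data for \eqref{KGM} is well-prepared for a classical solution $(f_\pm,F)$ if the following two conditions hold.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} At $t=0$, we have $f^\eps_\pm\to f_\pm$ in the sense of distributions, $F^\eps\to F$ in $L^2$, and $\cK[\Phi]\to\sum_\sigma\iint\omega f_\sigma$.
\item\label{A2} For some $M_0$, the sum of those eigenvalues of $\cG[\Phi_\pm](0)$ that exceed $M_0\eps^3$ tends to $0$.
\end{enumerate}
\end{defi}

Condition \ref{A2} holds in particular if $\cG[\Phi_\pm](0)\le M_0\eps^3$. Every classical solution admits well-prepared data (Proposition \ref{data}).

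\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{s:main} states the results and explains the proof.
\item Section \ref{s:KGM} contains the estimates on mKGM and the selection of modes.
\item Section \ref{s:RVM} proves weak-strong uniqueness for RVM.
\item Section \ref{s:limit} passes to the limit in the selected modes.
\item Section \ref{s:data} constructs well-prepared data and the counterexamples.
\item Sections \ref{s:proof} and \ref{s:mono} prove the kinetic and the monokinetic theorems.
\item Section \ref{s:concl} lists what remains open.
\end{itemize}

\section{Main results}\label{s:main}

\begin{thm}\label{main}
Let $(f_\pm,F)$ be a classical solution of \eqref{RVM} on $[0,T]$, and let $(\Phi,\bA)$ be solutions of \eqref{KGM} with well-prepared data. Then the following holds as $\eps\to0$.
\begin{enumerate}[label=\roman*)]
\item For $\sigma=\pm$ and every $\psi\in C_c^\infty(\R^6)$,
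\[
\sup_{t\in[0,T]}\Big(\|F^\eps-F\|+\Big|\cK[\Phi_\sigma]-\iint\omega f_\sigma\Big|+\Big|\iint\psi\,(f^\eps_\sigma-f_\sigma)\Big|\Big)\to0 .
\]
\item The density and the current converge strongly in $L^1([0,T]\times\R^3)$:
\[
\rho^\eps\to\sum_\sigma\int f_\sigma\frac{dp}\omega,\qquad \bJ^\eps\to\sum_\sigma\sigma\int(1,v)f_\sigma\,dp .
\]
\end{enumerate}
\end{thm}

The preprint \cite{OAI} proves the following for one species ($f_-=0$). If $0\le f_+(0)\in C_c^\infty$, if $F(0)\in L^2$ has bounded derivatives of all orders, and if the constraints hold, then \eqref{RVM} has a global smooth solution, with $F$ continuous in $L^2$ and $f_+$ compactly supported on bounded time intervals. We use this only in the next statement.

\begin{cor}\label{global}
For such one-species data, of any size, the conclusions of Theorem \ref{main} hold for every $T<\infty$.
\end{cor}

Condition \ref{A2} cannot be removed, and the power $\eps^3$ is sharp.

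\begin{thm}\label{sharp}
Let $\Lambda_\eps\to\infty$. There are a classical solution on some interval $[0,T]$ and data satisfying \ref{A1}, with $\cG[\Phi_\pm](0)\le\Lambda_\eps\eps^3$ for small $\eps$, such that
\[
\liminf_{\eps\to0}\ \sup_{t\in[0,T']}\|F^\eps-F\|>0\qquad\text{for every }T'\in(0,T].
\]
The same failure occurs for some data satisfying \ref{A1} with $N_+=N_-=1$.
\end{thm}

The last result concerns the setting of \cite{Sa}. The relativistic Euler-Maxwell system is
\begin{equation}\label{REM}
\partial_\alpha F^{\alpha\beta}=\rho\bU^\beta,\quad dF=0,\quad\partial_\alpha(\rho\bU^\alpha)=0,\quad\bU^\alpha\partial_\alpha\bU_\beta=F_{\alpha\beta}\bU^\alpha,\quad\bU^\alpha\bU_\alpha=-1,\quad\bU^0>0,
\end{equation}
and the modulated energy of \cite{Sa} is $H^\eps=\frac12\sum_\alpha\|(\bD_\alpha-i\bU_\alpha)\Phi\|^2+\frac12\|F^\eps-F\|^2$.

\begin{thm}\label{mono}
Let $(\bU,F,\rho)$ be a $C^1$ solution of \eqref{REM} on $[0,T]$ with $\bU\in C^2_b$, $F\in C([0,T];L^2)$ and $0\le\rho\in C([0,T];L^1)$. Let $N\ge1$ be arbitrary, and assume that $\|\varphi^\eps\|$ and $H^\eps(0)$ are bounded. Then, for $t\in[0,T]$ and $\eps\le1$, we have $H^\eps(t)\le C(H^\eps(0)+\eps^2)$ and
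\[
\|\rho^\eps-\rho\|_{L^1}+\|\bJ^\eps-\rho\bU\|_{L^1}+\|\sqrt{\rho^\eps}-\sqrt\rho\|^2\le C\Big(\|\rho^\eps(0)-\rho(0)\|_{L^1}+\sqrt{H^\eps(0)/\eps}+\sqrt\eps\Big).
\]
\end{thm}

\subsection{Comment}

Theorem \ref{main} says that \ref{A1} propagates in time. It asks for no rate and no regularity of the initial Wigner functions, and the crossing of classical trajectories is no obstruction. Point ii) cannot be uniform in time, because only weak convergence of the matter is assumed at $t=0$.

Theorem \ref{mono} contains the convergence statement of \cite[Theorem 2.1]{Sa}. That theorem assumes a uniform weighted energy bound and $H^\eps(0)=O(\eps^2)$, and it gives no rate for $\rho^\eps$ or $\bJ^\eps$. Here no weight is needed and $H^\eps(0)=o(\eps)$ suffices. Under the hypotheses of \cite{Sa}, both quantities converge in $L^\infty_tL^1_x$ at the rate $\sqrt\eps$. The bound on $H^\eps(t)$ is already contained in Salvi's proof.

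\subsection{Idea of the proof}

The only uniform bound on $F^\eps$ is in $L^2$. This raises three difficulties.

First, the charge of the Klein-Gordon equation is not a positive form. Unlike in \cite{LP}, the occupation numbers are not conserved: a concentrated field may amplify a mode by creating pairs. We discard a mode as soon as its occupation number reaches $M\eps^3$, and we show that the discarded modes carry an initial energy $O(M^{-1/2})$. The occupation numbers are measured in a norm weaker than $H^{1/2}\times H^{-1/2}$ by one logarithm. This norm is weak enough for its evolution to be controlled by $\|E^\eps\|$. It is also strong enough to exclude a flux of particles through $|p|=\infty$.

Second, we must pass to the limit in the Lorentz force. As in the work of DiPerna and Lions \cite{DL}, we do so by velocity averaging \cite{GLPS}. Averaging lemmas for Wigner equations, including equations with electromagnetic fields, are due to Golse and M\"oller \cite{GM1,GM2}. We prove a spacetime version for the Klein-Gordon equation, which uses only the energy and the bound on the occupation numbers.

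Third, the discarded modes may gain energy later, so the limit solves RVM only up to a current dominated by the energy defect. We prove that such a solution coincides with the classical one. The proof uses a modulated energy in the sense of Brenier \cite{Br}; see \cite{BDS} for its use with defect measures. Particles with bounded momenta are controlled in $H^{-1}$, in the spirit of Loeper \cite{Lo}. We subtract their boosted Coulomb field, which exploits the non-resonance found by Glassey and Strauss \cite{GS} (see also \cite{BGP}). Everything else is controlled by its energy. A different uniqueness result, for fields in $H^1$ and bounded momenta, is proved in \cite{CI}.

\section{Klein-Gordon-Maxwell system}\label{s:KGM}

In this section and in Section \ref{s:limit}, $(\Phi,\bA)$ is a family of solutions of \eqref{KGM} with $\cE^\eps\le C$, and $I=(-1,T+1)$. In particular $\|F^\eps(t)\|\le C$ for all $t\in\R$.

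\subsection{Occupation numbers}

Let $\Omega^2=1-\sum_{j=1}^3D_j^2$, so that $\|\Omega u\|^2=\|u\|^2+\sum_j\|D_ju\|^2$. The Klein-Gordon equation reads $\eps^2\partial_t^2\Phi=-\Omega^2\Phi$, and
\[
\partial_t\Omega^2=X:=-i(E^\eps\cdot D+D\cdot E^\eps).
\]
We use the diamagnetic inequality \cite{AHS} and the magnetic Lieb-Thirring inequality \cite[Chapter 4]{LS}, whose constants do not depend on $A$:
\begin{equation}\label{LT}
|e^{-s\Omega^2}(x,x')|\le(4\pi s\eps^2)^{-3/2},\qquad \int|u|^{10/3}dx\le C\big(\eps^{-3}\|u\|_\op^2\big)^{2/3}\|\Omega u\|^2 .
\end{equation}
For $\lambda\ge1$ and $m\ge0$, set
\[
\chi_m(\lambda)=\frac1{m+\lambda},\qquad \chi_*(\lambda)=\sum_{j\ge1}\frac{2^j}{j^2(4^j+\lambda)}\asymp\frac1{\sqrt\lambda\,\log^2(2\lambda)},\qquad R_m=\chi_m(\Omega^2).
\]
Note that $\chi_*\le1$, that $\chi_*$ decreases and that $\lambda\chi_*$ increases. For $\chi=\chi_m$ or $\chi=\chi_*$, define
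\[
G_\chi[u,w]=u^*\Omega^2\chi(\Omega^2)u+w^*\chi(\Omega^2)w,\qquad \cN_\chi=\tr G_\chi .
\]

\begin{lem}\label{gram}
If $\bD_0u=w$ and $\bD_0w=-\Omega^2u+\eps r$, then
\[
\Big|\frac d{dt}\cN_\chi\Big|\le C\eps^{-3/2}\|G_\chi\|_\op^{1/2}\big(\|\Omega u\|+\|w\|\big)+2\|r\|\|w\| .
\]
\end{lem}

\begin{proof}
Write $\chi(\lambda)=\sum_jc_j(m_j+\lambda)^{-1}$ with $c_j>0$. We have $\partial_tR_m=-R_mXR_m$ and $\Omega^2R_m=1-mR_m$. The terms of order $1/\eps$ cancel, and
\[
\frac d{dt}\cN_\chi=\tr(X\Gamma)+2\Re(r,\chi(\Omega^2)w),\qquad \Gamma=\sum_jc_jR_{m_j}(m_juu^*-ww^*)R_{m_j}.
\]
Let $k(\lambda)=(\chi(\lambda)/\lambda)^{1/2}$. For $\lambda\ge1$ we have $k(\lambda)^2\le C\sum_{j\ge1}j^{-2}8^{-j}e^{-\lambda/4^j}$. Since $\sum j^{-2}<\infty$, the first inequality in \eqref{LT} gives
\begin{equation}\label{HSbound}
\|k(\Omega^2)E^\eps\|_\HS\le C\eps^{-3/2}\|E^\eps\| .
\end{equation}
As $\Gamma$ is self-adjoint,
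\[
|\tr(X\Gamma)|\le2|\tr(E^\eps\cdot D\,\Gamma)|\le C\eps^{-3/2}\|\Omega\,\Gamma\,k(\Omega^2)^{-1}\|_\HS .
\]
Left and right multiplication by $\Omega^2$ are commuting self-adjoint operators on the space of Hilbert-Schmidt operators. Call $\lambda$ and $\lambda'$ their spectral variables. Then $\Gamma$ is obtained from $uu^*$ and $ww^*$ by the multipliers
\[
\sum_j\frac{c_jm_j}{(m_j+\lambda)(m_j+\lambda')}\le\chi(\lambda'),\qquad \sum_j\frac{c_j}{(m_j+\lambda)(m_j+\lambda')}\le k(\lambda)k(\lambda').
\]
The second bound is the Cauchy-Schwarz inequality. Therefore
\[
\|\Omega\,\Gamma\,k(\Omega^2)^{-1}\|_\HS\le\|\Omega u\|\,\|\Omega\chi(\Omega^2)^{1/2}u\|_\op+\|\chi(\Omega^2)^{1/2}w\|_\op\|w\| ,
\]
and both operator norms are at most $\|G_\chi\|_\op^{1/2}$.
\end{proof}

\begin{defi}
A family $\phi$ of vector-valued solutions of the linear equation $\bD^\alpha\bD_\alpha\phi=\phi$ is $M$-diffuse if $\cK[\phi]\le C$ on $\R$ and $G_{\chi_*}[\phi,\bD_0\phi]\le M\eps^3$ on $I$.
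\end{defi}

If $\phi$ is $M$-diffuse, then so is $\phi\Theta$ for any family of orthogonal projectors $\Theta$. Moreover, by \eqref{LT}, we have on $I$
\begin{equation}\label{diffuse}
\|\phi\|_\op+\|\Omega^{-1}\bD_0\phi\|_\op\le C_M\eps^{3/2},\qquad\|\phi\|_{L^{10/3}}\le C_M .
\end{equation}

\begin{prop}[Selection of modes]\label{select}
Assume \ref{A2}, and let $\sigma=\pm$ and $M>2M_0$. There are orthogonal projectors $\Pi$, depending on $\eps$ but not on time, such that $\Phi_\sigma\Pi$ is $M$-diffuse and
\[
\cG[\Phi_\sigma\Pi](0)\le M_0\eps^3,\qquad\limsup_{\eps\to0}\cK[\Phi_\sigma\Pi^\perp](0)\le CM^{-1/2},
\]
with $C$ independent of $M$.
\end{prop}

\begin{proof}
Let $G(t)=G_{\chi_*}[\Phi_\sigma,\bD_0\Phi_\sigma](t)\le2\cG[\Phi_\sigma](t)$. Start from the spectral projector $\Pi$ of $\cG[\Phi_\sigma](0)$ on $[0,M_0\eps^3]$, and let $t$ increase from $0$ to $T+1$. Each time the largest eigenvalue of $\Pi G(t)\Pi$ reaches $M\eps^3$, remove its eigenspace from the range of $\Pi$. This happens finitely many times, because $N_\sigma$ is finite.

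Between two removals, Lemma \ref{gram} applied to $\Phi_\sigma\Pi$ gives $|\frac d{dt}\tr(\Pi G)|\le C\sqrt M$. Each removed dimension lowers $\tr(\Pi G)$ by $M\eps^3$. This trace is nonnegative and initially at most $2\cE^\eps$. So the number $n$ of removed dimensions satisfies $nM\eps^3\le C(1+\sqrt M)$.

Starting from the projector so obtained, repeat the procedure from $t=0$ down to $t=-1$. Shrinking $\Pi$ preserves the bounds already obtained. The removed dimensions carry an initial energy at most $M_0\eps^3\cdot C\eps^{-3}M^{-1/2}$. The modes left out at the start carry an initial energy $o(1)$, by \ref{A2}.
\end{proof}

The next lemma expresses quantities at a fixed time through time averages.

\begin{lem}\label{equi}
Let $\phi$ be $M$-diffuse, let $m\ge0$, and let $\eta=1$ or $\eta\in C_c^\infty(\R^3;\R)$. Put $u=\eta\phi$ and $w=\eta\bD_0\phi$. If $t_\eps\to t$ and $[t,t+\delta]\subset I$, then
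\[
\limsup_{\eps\to0}\Big|\cN_{\chi_m}(t_\eps)-\frac2\delta\int_t^{t+\delta}(u,\Omega^2R_mu)\,ds\Big|\le C_{M,m,\eta}\,\delta .
\]
\end{lem}

\begin{proof}
The pair $(u,w)$ satisfies the equations of Lemma \ref{gram} with $r=-2\nabla\eta\cdot D\phi-\eps(\Delta\eta)\phi$, which is bounded in $L^2$. Since $\Omega\eta\Omega^{-1}$ is uniformly bounded, \eqref{diffuse} gives $G_{\chi_m}[u,w]\le C\eps^3$. Hence $\cN_{\chi_m}$ is uniformly Lipschitz on $I$. Next,
\[
\eps\frac d{dt}\Re(u,R_mw)=(w,R_mw)-(u,\Omega^2R_mu)+\eps\Re(u,R_mr)-\eps\Re(R_mu,XR_mw).
\]
By \eqref{HSbound}, $|(R_mu,XR_mw)|\le C\|E^\eps R_m\|_\HS\|u\|_\op\|w\|\le C$. So the two terms of $\cN_{\chi_m}$ have the same integral over $[t,t+\delta]$, up to $O(\eps)$.
\end{proof}

\subsection{Two-point functions}

Define
\[
a_\alpha=\int_0^1F^\eps_{\alpha\beta}(\bx+s\eps\by)y^\beta\,ds,\qquad b_\alpha=\int_0^1sF^\eps_{\alpha\beta}(\bx+s\eps\by)y^\beta\,ds,\qquad\partial'_\alpha=\eps\partial_{x^\alpha}-\partial_{y^\alpha}.
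\]
For all $(t,\by)$, we have $\|a\|_{L^2_x}+\|b\|_{L^2_x}\le C|\by|$. Differentiating the phase in $\tau_\by$ gives
\begin{equation}\label{dtau}
\partial_{y^\alpha}\tau_\by u=\tau_\by\bD_\alpha u+i\eps b_\alpha\tau_\by u,\qquad\bD_\alpha\tau_\by u=\tau_\by\bD_\alpha u+i\eps a_\alpha\tau_\by u .
\end{equation}
It follows that
\begin{equation}\label{dQ}
\partial_{y^\alpha}Q[u,w]=Q[\bD_\alpha u,w]+i\eps b_\alpha Q[u,w],\qquad\partial'_\alpha Q[u,w]=Q[u,\bD_\alpha w]+i\eps(a-b)_\alpha Q[u,w].
\end{equation}
For a solution $\phi$ of the linear equation, these identities give
\begin{equation}\label{current}
\partial_\bx^\alpha\cJ_\alpha[\phi]=ia^\alpha\cJ_\alpha[\phi],\qquad\cJ_\alpha[\phi]=-i\Big(\partial_{y^\alpha}-\frac\eps2\partial_{x^\alpha}\Big)Q[\phi,\phi]+\eps\Big(\frac a2-b\Big)_\alpha Q[\phi,\phi].
\end{equation}
We also record that
\begin{equation}\label{sym}
Q[w,u](\bx,\by)=\overline{Q[u,w](\bx+\eps\by,-\by)} .
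\end{equation}

\begin{lem}\label{twopoint}
Let $\phi$ be $M$-diffuse. Whenever $t$ and $t+\eps y^0$ belong to $I$, we have
\begin{gather}
\int_{\R^3}|Q[\phi,w](\bx,\by)|^2dy\le C_M|w(\bx)|^2,\label{L2}\\
\|\tau_\by\phi-\phi\|\le C|\by|,\qquad\|\tau_\by\phi-\tau_{\by'}\tau_{\by-\by'}\phi\|\le C_M\big(\eps|\by||\by'|\big)^{2/5}.\label{hol}
\end{gather}
\end{lem}

\begin{proof}
The integral in \eqref{L2} is at most $\eps^{-3}\|\phi(t+\eps y^0)\|_\op^2|w(\bx)|^2$. The first bound in \eqref{hol} follows from $\frac d{ds}\tau_{s\by}\phi=\tau_{s\by}(y^\alpha\bD_\alpha\phi)$.

By the Stokes formula on the triangle with vertices $\bx$, $\bx+\eps\by'$ and $\bx+\eps\by$, we have $\tau_{\by'}\tau_{\by-\by'}\phi=e^{i\eps\mathfrak f}\tau_\by\phi$, where $\mathfrak f$ is real and $\|\mathfrak f\|_{L^2_x}\le C|\by||\by'|$. Thus $\|e^{i\eps\mathfrak f}-1\|_{L^5_x}\le C(\eps|\by||\by'|)^{2/5}$. We conclude with H\"older's inequality and the $L^{10/3}$ bound in \eqref{diffuse}.
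\end{proof}

By \eqref{sym} and \eqref{L2}, the functions $Q[\phi,\phi]$, $Q[\phi,\bD_\alpha\phi]$ and $Q[\bD_\alpha\phi,\phi]$ are bounded in $L^2_{x,y}$, uniformly for such $t$ and $y^0$.

\section{Relativistic Vlasov-Maxwell system}\label{s:RVM}

We write $\cL(E,B)=(\nabla\times B,-\nabla\times E)$. This operator is skew-adjoint on $L^2$.

\begin{defi}\label{diss}
A dissipative solution with energy $\cE$ on $[0,T]$ is a triple $(g_\pm,\tilde F)$, weakly continuous in time, with the following properties.
\begin{enumerate}[label=\roman*)]
\item For all $t$, the defect $\fD(t)=\cE-\frac12\|\tilde F\|^2-\sum_\sigma\iint\omega g_\sigma$ is nonnegative.
\item We have $0\le g_\sigma\le C\omega$, the mass $\iint g_\sigma$ is constant, and $g_\sigma$ is a weak solution of the Vlasov equation in \eqref{RVM} with field $\tilde F$.
\item We have $\partial_t\tilde F=\cL\tilde F-(j[g]+\mathfrak j,0)$, where $|\langle\mathfrak j,Z\rangle|\le\int_0^T\fD(t)\|Z(t)\|_{L^\infty}dt$ for all test fields $Z$.
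\end{enumerate}
\end{defi}

\begin{prop}[Weak-strong uniqueness]\label{WS}
Suppose that a dissipative solution has the same initial data as a classical solution $(f_\pm,F)$, and that $\fD(0)=0$. Then $(g_\pm,\tilde F)=(f_\pm,F)$ and $\fD=0$ on $[0,T]$.
\end{prop}

\begin{proof}
Put $h_\sigma=g_\sigma-f_\sigma$, $\Xi=\tilde F-F$, $\cW(t)=\int_0^t\|\Xi\|$ and $\mathfrak F(E,B)=E+v\times B$.

\emph{Step 1: bounded momenta.} We have $h_\sigma(0)=0$ and
\begin{equation}\label{heq}
(\partial_t+v\cdot\nabla_x)h_\sigma=-\sigma\nabla_p\cdot\big(\mathfrak F(F)h_\sigma+\mathfrak F(\Xi)g_\sigma\big).
\end{equation}
Let $\psi\in H^1(\R^6)$ be supported in $|p|\le R$. Transport it backward from time $t$ along the characteristics of $F$. This flow is Lipschitz and preserves the Lebesgue measure. So the transported function has $H^1$ norm at most $C\|\psi\|_{H^1}$. It is supported in $|p|\le R+CT$, where $g_\sigma$ is bounded. Testing \eqref{heq} against it, first for smooth $\psi$, we get
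\begin{equation}\label{Hm1}
\Big|\iint\psi h_\sigma(t)\Big|\le C_R\|\psi\|_{H^1}\cW(t).
\end{equation}

\emph{Step 2: a corrected field.} Choose $R_0$ such that $\omega\le R_0$ on the support of $f_\pm$, and set $\Lambda=\|E\|_{L^\infty}+1$. Let $\kappa$ be smooth and convex, with $\kappa(s)=0$ for $s\le0$ and $\kappa(s)=s-1$ for $s\ge2$. From now on, $\kappa$ and $\theta=1-\kappa'$ are evaluated at $\omega-R_0-\Lambda t$. Thus $0\le\theta\le1$, $\theta$ has bounded support in $p$, and $\theta f_\sigma=f_\sigma$.

The Fourier transform of the field of a point charge with velocity $v$ is
\[
e_0(k,p)=\frac{i\big((v\cdot k)v-k,\ k\times v\big)}{|k|^2-(v\cdot k)^2},\qquad\text{and it satisfies}\qquad\big(-iv\cdot k-\cL(k)\big)e_0=-(v,0).
\]
For $p$ bounded, $e_0$ is smooth for $k\ne0$ and homogeneous of degree $-1$ in $k$. Let $e=(1-\psi_0(k/L))e_0$, and let $e(p)$ be the associated Fourier multiplier in $x$. Its convolution kernel has $L^1$ norm $O(1/L)$. Define
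\[
F_1=\sum_\sigma\sigma\int e(p)\,(\theta h_\sigma)\,dp,\qquad F_*=F+F_1 .
\]
Since $\theta h_\sigma$ is bounded, we can fix $L$ so large that $\|F_1\|_{L^\infty}\le1$. Then $\|E_*\|_{L^\infty}\le\Lambda$. By \eqref{heq},
\begin{equation}\label{Fstar}
\partial_tF_*=\cL F_*-(j[\theta g],0)+S,
\end{equation}
where
\[
S=\big(\psi_0(-i\nabla/L)j[\theta h],0\big)+\sum_\sigma\int\Big(\sigma e(p)(\partial_t\theta\,h_\sigma)+\nabla_p(\theta e(p))\cdot\big(\mathfrak F(F)h_\sigma+\mathfrak F(\Xi)g_\sigma\big)\Big)dp .
\]
The operators $\psi_0(-i\nabla/L)$, $e(p)$ and their $p$-derivatives map $L^2_x$ to $H^1_x$, and $F$ is Lipschitz in $x$. Pair $F_1$ and $S$ with a function in $L^2_x$, and apply \eqref{Hm1} to every term containing $h_\sigma$. In the remaining term, $g_\sigma$ is bounded on the support of $\theta$. This gives
\begin{equation}\label{F1}
\|F_1\|\le C\cW,\qquad\|S\|\le C(\cW+\|\Xi\|).
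\end{equation}

\emph{Step 3: the modulated energy.} Set
\[
\cH=\fD+\sum_\sigma\iint\kappa g_\sigma+\frac12\|\tilde F-F_*\|^2=\cE+\sum_\sigma\iint(\kappa-\omega)g_\sigma-(\tilde F,F_*)+\frac12\|F_*\|^2 .
\]
The three terms in the first expression are nonnegative, and they vanish at $t=0$. The function $\kappa-\omega+R_0+\Lambda t+1$ has compact support in $p$. Its time derivative is $\Lambda\theta$ and its $p$-gradient is $-\theta v$. The Vlasov equation and the conservation of mass therefore give
\[
\frac d{dt}\sum_\sigma\iint(\kappa-\omega)g_\sigma=-\Lambda\sum_\sigma\iint\kappa'g_\sigma-(\tilde E,j[\theta g]).
\]
Here $j[\theta g]\in L^1\cap L^\infty$, so a cutoff in $x$ can be removed. Next, we use \eqref{Fstar} and point iii) of Definition \ref{diss}, after a mollification in $x$, which does not increase $\|E_*\|_{L^\infty}$. Since $j[g]=j[\theta g]+j[\kappa'g]$, we obtain in the sense of distributions
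\[
\frac d{dt}\Big(\frac12\|F_*\|^2-(\tilde F,F_*)\Big)\le(\tilde E,j[\theta g])+\Lambda\Big(\sum_\sigma\iint\kappa'g_\sigma+\fD\Big)-(\tilde F-F_*,S).
\]
Adding the two relations, we find $\cH'\le\Lambda\fD+\sqrt{2\cH}\,\|S\|$. By \eqref{F1}, $\cW'=\|\Xi\|\le\sqrt{2\cH}+C\cW$. Hence $(\cH+\cW^2)'\le C(\cH+\cW^2)$. The function $\cH$ is continuous by its second expression, so Gronwall's lemma gives $\cH=\cW=0$. Finally $h_\sigma=0$ by \eqref{Hm1}.
\end{proof}

\section{Limit of diffuse families}\label{s:limit}

For densities $g=(g_+,g_-)$, set
\[
Q_g(\bx,\by)=\sum_\sigma\int e^{i\sigma(p\cdot y-\omega y^0)}g_\sigma(\bx,p)\,\frac{dp}\omega .
\]

\begin{prop}\label{limit}
Let $\phi$ be $M$-diffuse, and suppose that $F^\eps$ converges weakly-$*$ to $\tilde F$ in $L^\infty(I;L^2)$. Along a subsequence, there are densities $g_\pm\ge0$, weakly continuous in $t\in I$, with the following properties.
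\begin{enumerate}[label=(\alph*)]
\item For every fixed $\by$, $Q[\phi,\phi]\to Q_g$ in $L^1_\loc(I\times\R^3)$. Moreover $Q[\bD_\alpha\phi,\phi]$ and $-Q[\phi,\bD_\alpha\phi]$ tend to $\partial_{y^\alpha}Q_g$ in the sense of distributions in $\bx$.
\item Each $g_\sigma$ solves the Vlasov equation with field $\tilde F$, and $\partial_t\int g_\sigma dp+\nabla\cdot\int vg_\sigma dp=0$.
\item If $t_\eps\to t\in I$, then $W[\phi](t_\eps)\to g_+(t,x,p)-g_-(t,x,-p)$ in the sense of distributions, and
\[
\sum_\sigma\iint\omega g_\sigma(t)\le\liminf_{\eps\to0}\cK[\phi](t_\eps).
\]
\item If $\cG[\phi](0)\le M_0\eps^3$, then $g_\sigma\le M_0\omega$.
\end{enumerate}
\end{prop}

The point of (d) is that the bound does not depend on $M$. In the rest of this section, constants may depend on $M$.

\subsection{The averaging lemma}

\begin{lem}\label{avg}
If $\phi$ is $M$-diffuse, then $Q[\phi,\phi]$ is precompact in $L^1_\loc(I\times\R^3\times\R^4)$ as $\eps\to0$.
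\end{lem}

\begin{proof}
Let $u=\vartheta(t)\phi$ with $\vartheta\in C_c^\infty(I)$, and let $Q=Q[u,u]$. We have $\bD^\alpha\bD_\alpha u=u+\eps r$, with $r$ bounded in $L^\infty_tL^2_x$. By \eqref{dQ},
\begin{equation}\label{two}
\begin{aligned}
(\partial_\by^\alpha\partial_{y^\alpha}-1)Q&=\eps\big(Q[r,u]+ib^\alpha Q[\bD_\alpha u,u]+i\partial_\by^\alpha(b_\alpha Q)\big),\\
(\partial'^\alpha\partial'_\alpha-1)Q&=\eps\big(Q[u,r]+i(a-b)^\alpha Q[u,\bD_\alpha u]+i\partial'^\alpha((a-b)_\alpha Q)\big).
\end{aligned}
\end{equation}
Put $\|S\|_*=\int|S|(1+|\by|)^{-6}d\bx\,d\by$. By the Cauchy-Schwarz inequality and the $L^2_{x,y}$ bounds above, each bracket in \eqref{two} has the form $S^0+\partial_\by S^1+\eps\partial_\bx S^2$ with $\|S^j\|_*\le C$. In the same way, $Q$, $\partial_\by Q$ and $\eps\partial_\bx Q$ are bounded in $\|\cdot\|_*$.

Let $(\bk,\bp)$ be the Fourier variables of $(\bx,\by)$. Applying the multiplier $\psi_0(\eps\bk/L)\psi_0(\bp/L)$ changes $Q$ by $O(1/L)$ in $\|\cdot\|_*$. So it is enough to treat the truncated function for each fixed $L$, and constants may now depend on $L$. Let $Q_\nu$ be its dyadic piece with $|\bk|\asymp\nu$, where $1\le\nu\le C/\eps$. We claim that on each compact set
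\begin{equation}\label{gain}
\|Q_\nu\|_{L^1}\le C\nu^{-1/65}.
\end{equation}
The lemma follows, because the part with $|\bk|\le\nu_0$ has bounded first derivatives in $L^1_\loc$ for each $\nu_0$.

To prove \eqref{gain}, consider the symbols
\[
P_1=p^\alpha p_\alpha+1,\qquad P_2=\nu^{-1}(\eps k^\alpha k_\alpha-2k^\alpha p_\alpha).
\]
On the Fourier support of $Q_\nu$, they have bounded derivatives of all orders in $(\bk/\nu,\bp)$. Use the first equation of \eqref{two} and the difference of the two equations. Since $\eps\le C/\nu$, both $P_1Q$ and $P_2Q$ equal $\nu^{-1}$ times an expression of the above form. For $0<\delta\le1$, put $z_j=\psi_0(P_j/\delta)$, and split
\[
1=(1-z_1)+z_1(1-z_2)+z_1z_2 .
\]

In the first two parts we divide by $P_1$ and $P_2$ respectively. The resulting multipliers of the $S^j$ have bounded support in $(\bk/\nu,\bp)$, and their derivatives of order $n$ in these variables are $O(\delta^{-1-n})$. After $15$ integrations by parts, their kernels have norm $O(\delta^{-16})$ in $L^1$ with weight $(1+|\by|)^6$. These two parts thus contribute $O(\delta^{-16}\nu^{-1})$ in $\|\cdot\|_*$.

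On the support of $z_1z_2$, we have $|p_0\mp\omega|\le2\delta$ for one of the signs, and $p$ belongs to
\[
\Sigma_\bk=\{p:\ |p|\le C,\ \min_\pm|P_2(\bk,(\pm\omega,p))|\le C\delta\}.
\]
Here $P_2(\bk,(\pm\omega,p))=c_0\omega+c\cdot p+c'$ with $|c_0|+|c|\asymp1$. If $|c_0|\le|c|/2$, its derivative in the direction of $c$ is bounded below. Otherwise, its second derivative in any direction is bounded below in absolute value. In both cases $|\Sigma_\bk|\le C\delta^{1/2}$.

The inverse Fourier transform in $p_0$ of the third multiplier, evaluated at $s$, is bounded by $C\delta(1+\delta|s|)^{-2}\mathbf 1_{\Sigma_\bk}(p)$. We apply the Cauchy-Schwarz inequality in $p$ and Plancherel's theorem in $(\bx,y)$. For every $\by$, the third part then has $L^2_\bx$ norm at most
\[
C\delta^{1/4}\sup_{y^0}\|Q\|_{L^2_{\bx,y}}\le C\delta^{1/4}.
\]
The choice $\delta=\nu^{-4/65}$ gives \eqref{gain}.
\end{proof}

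\subsection{Proof of Proposition \ref{limit}}

Write $Q^\eps=Q[\phi,\phi]$ and $\cJ^\eps=\cJ[\phi]$. Along a subsequence, $Q^\eps\to Q$ in $L^1_\loc$.

\emph{Step 1: the form of the limit.} By \eqref{hol}, $\|\tau_\by\phi-\tau_{\by'}\phi\|\le C|\by-\by'|+o(1)$, locally uniformly. So the convergence also holds in $L^1_\loc$ for each fixed $\by$, and $Q$ is continuous in $\by$ with values in $L^1_\loc$. Again by \eqref{hol}, for $0\le\eta\in C_c^\infty(I\times\R^3)$,
\begin{equation}\label{posdef}
\int\eta\,\langle\tau_\by\phi,\tau_{\by'}\phi\rangle\,d\bx\to\int\eta\,Q(\bx,\by-\by')\,d\bx .
\end{equation}
Thus $\int\eta Q\,d\bx$ is a continuous positive definite function of $\by$. By Bochner's theorem, $Q=\int e^{ip_\alpha y^\alpha}\mu(\bx,d\bp)$ for a nonnegative measure $\mu$ in $(\bx,\bp)$. By \eqref{two}, $\mu$ is carried by the mass shell $p^\alpha p_\alpha=-1$.

For $\zeta$ in the Schwartz class of $\R^3$, put $\hat\zeta(p)=\int\zeta e^{ip\cdot y}dy$. Then \eqref{posdef} gives
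\begin{equation}\label{husimi}
\int\eta\Big|\int\zeta\,\tau_y\phi\,dy\Big|^2d\bx\to\int\eta|\hat\zeta(p)|^2d\mu .
\end{equation}
On the other hand, for any $u$ we have the pointwise bound
\begin{equation}\label{point}
\Big|\int\zeta\,\tau_yu\,dy\Big|\le\eps^{-3/2}\|u\|_\op\|\zeta\| .
\end{equation}
So the $(\bx,p)$-marginal of $\mu$ has a bounded density. We parametrize the two sheets of the mass shell by $(p^0,p)=\sigma(\omega(q),q)$. This gives $Q=Q_g$ with $0\le g_\sigma\le C\omega$. Divide $\|\tau_\by\phi-\phi\|^2\le C|\by|^2$ by $|\by|^2$, use \eqref{posdef}, and let $\by\to0$. We obtain $\iint\omega g_\sigma\le C$ for almost every $t$. In particular $\partial_\by Q_g$ is continuous in $\by$ with values in $L^1_\loc$.

By \eqref{dQ}, the last two limits in (a) hold in the sense of distributions in $(\bx,\by)$. They hold for each fixed $\by$ by the equicontinuity of $\tau_\by\phi$ and by \eqref{sym}. This proves (a). In particular $\cJ^\eps_\alpha\to\cJ_\alpha:=-i\partial_{y^\alpha}Q_g$, and this convergence also holds weakly in $L^2_\loc$.

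\emph{Step 2: the Vlasov equation.} Let $Z\in C_c^\infty(I\times\R^3\times\R^4)$. We must find the limit of $\int Za^\alpha\cJ^\eps_\alpha$. Let $a_L$ be defined like $a$, with $F^\eps$ replaced by its convolution with a compactly supported spacetime mollifier at scale $\eps/L$. We have
\[
\int_{|\by|\le R}\Big|\int_0^1e^{is\eps k_\alpha y^\alpha}ds\Big|^2d\by\le\frac{C_R}{1+\eps|\bk|},
\]
and the multiplier of the mollifier differs from $1$ by $O(\min(1,\eps|\bk|/L))$. After a cutoff in time, Plancherel's theorem gives $\|a-a_L\|_{L^2(\operatorname{supp}Z)}\le CL^{-1/2}$. As $\cJ^\eps$ is bounded in $L^2_\loc$, it suffices to treat $a_L$ for fixed $L$.

On the support of $Z$, the functions $a_L$, $\partial_\by a_L$ and $\eps\partial_\bx a_L$ are bounded by $C_LF^\sharp(\bx)$, where $F^\sharp$ is the average of $|F^\eps|$ over the spacetime ball of center $\bx$ and radius $C\eps$. Young's inequality gives $\|F^\sharp(t)\|\le C$ and $\|F^\sharp(t)\|_{L^5}\le C\eps^{-9/10}$.

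Now insert the second identity of \eqref{current}. By \eqref{L2}, the term containing $(\frac a2-b)Q^\eps$ is at most
\[
C_L\,\eps\sup_{t\in I}\|F^\sharp\|_{L^5}\|\phi\|_{L^{10/3}}\le C_L\eps^{1/10}.
\]
The other term equals $i\int(\partial_{y^\alpha}-\frac\eps2\partial_{x^\alpha})(Za_L^\alpha)\,Q^\eps$. Its first factor is bounded in $L^2_\bx L^\infty_\by$, and it tends in the sense of distributions to $\partial_{y^\alpha}(Z\tilde F^\alpha{}_\beta y^\beta)$. The second factor converges in $L^1_\loc$, and it is locally bounded in $L^{10/3}_\bx L^1_\by$ by \eqref{L2}. So it converges locally in $L^2_\bx L^1_\by$, and the product passes to the limit. We obtain
\[
\partial_\bx^\alpha\cJ_\alpha=i\tilde F_{\alpha\beta}y^\beta\cJ^\alpha,\qquad\text{that is,}\qquad p^\alpha\partial_\alpha\mu+\partial_{p_\beta}\big(\tilde F_{\alpha\beta}p^\alpha\mu\big)=0 .
\]
Use test functions that vanish near one sheet and do not depend on $p_0$ near the other. This gives the Vlasov equation for each $g_\sigma$. In particular $g_\sigma$ has a weakly continuous representative.

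\emph{Step 3: no flux through infinite momenta.} We first show that
\begin{equation}\label{log}
g_\sigma\le C\log^2(2\omega).
\end{equation}
Let $R\ge1$, and let $\hat\zeta\in C_c^\infty$ be supported in $R\le|p|\le2R$. Then $\zeta=\nabla\cdot\zeta'$ with $\zeta'$ in the Schwartz class and $\|\zeta'\|\le\|\zeta\|/R$. Split $\phi=\phi_1+\phi_2$, where $\phi_1=\mathbf 1_{\Omega\le R}\,\phi$. Since $\phi$ is $M$-diffuse,
\[
R^{-2}\|\Omega\phi_1\|_\op^2+\|\phi_2\|_\op^2\le\frac{2M\eps^3}{R^2\chi_*(R^2)}\le C\eps^3\,\frac{\log^2(2R)}R .
\]
By \eqref{dtau},
\[
\int\zeta\,\tau_y\phi\,dy=\int\zeta\,\tau_y\phi_2\,dy-\int\zeta'\cdot\tau_yD\phi_1\,dy-i\eps\int(\zeta'\cdot b)\,\tau_y\phi_1\,dy .
\]
Apply \eqref{point} to the three terms. The last one is $O(\eps)$ in $L^2_x$. Then \eqref{husimi} gives $g_\sigma/\omega\le C\log^2(2R)/R$ on the annulus, and \eqref{log} follows.

Let $e_\sigma=\int\omega g_\sigma dp\in L^\infty_tL^1_x$. For every $R\ge1$, splitting at $\omega=R$ gives
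\[
\int\frac{g_\sigma\,dp}{\omega\log(3\omega)}\le CR^2\log(3R)+\frac{e_\sigma}{R^2\log(3R)} .
\]
If $e_\sigma\ge1$, choose $R$ with $R^2\log(3R)=\sqrt{e_\sigma}\log3$. If $e_\sigma\le1$, the integral is at most $e_\sigma$. In both cases it is at most $C\sqrt{e_\sigma}$, so it is bounded in $L^2_x$.

Test the Vlasov equation with the momentum cutoff $\psi_0(n^{-1}\log\log(3\omega))$. The force term is $O(1/n)$ in $L^1_x$. Letting $n\to\infty$ gives the continuity equation in (b). In particular $\iint g_\sigma$ is constant. (A cutoff argument of this type gives the conservation of charge for bounded weak solutions in \cite{Re}.)

\emph{Step 4: fixed times.} Consider the first identity of \eqref{current} at $y^0=0$. Together with the $L^2_{x,y}$ bounds, it shows that $t\mapsto\iint\psi W[\phi]$ is uniformly Lipschitz on $I$ for each test function $\psi$. Its limit is identified by (a). This proves the first part of (c).

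For the second part, fix $m,h,\delta>0$ and put $\phi_m=mR_m\phi$. We have
\[
m\,\cN_{\chi_m}\le2\cK[\phi],\qquad\|\Omega\phi_m\|^2\le m(\phi,\Omega^2R_m\phi),\qquad\|\phi-\phi_m\|\le Cm^{-1/2}.
\]
The form $q_h(u)=\|u\|^2+h^{-2}\sum_{j=1}^3\|\tau_{he_j}u-u\|^2$ is bounded by $\|\Omega u\|^2$, and it is bounded on $L^2$ for fixed $h$. So Lemma \ref{equi} with $\eta=1$ gives
\[
\frac1\delta\int_t^{t+\delta}q_h(\phi)\,ds\le\cK[\phi](t_\eps)+C_m\delta+C_hm^{-1/2}+o(1).
\]
By \eqref{posdef}, the lower limit of the left side is at least the average over $[t,t+\delta]$ of
\[
\sum_\sigma\iint\Big(1+h^{-2}\sum_{j=1}^3|e^{ihp_j}-1|^2\Big)\frac{g_\sigma}\omega .
\]
Let $\delta\to0$, then $m\to\infty$, then $h\to0$. Weak continuity and Fatou's lemma give (c).

\emph{Step 5: a bound independent of $M$.} Let $\eta\in C_c^\infty(\R^3;[0,1])$ and $t\in I$. Apply Lemma \ref{equi} with $m=0$, for which $\cN_{\chi_0}\ge\|\eta\phi\|^2$. Then use (a), the conservation of mass, and (c) at time $0$. We get
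\begin{equation}\label{sub}
\limsup_{\eps\to0}\|\eta\phi(t)\|^2\le2\sum_\sigma\iint g_\sigma(0)\le2\limsup_{\eps\to0}\cK[\phi](0).
\end{equation}
By extraction of subsequences, the inequality between the two extreme terms holds for every $M$-diffuse family.

Let $\Theta$ be the spectral projector of the matrix $(\eta\phi(t))^*(\eta\phi(t))$ on $(3M_0\eps^3,\infty)$. The family $\phi\Theta$ is $M$-diffuse. Under the assumption of (d),
\[
\cK[\phi\Theta](0)\le M_0\eps^3\operatorname{rank}\Theta\le\tfrac13\|\eta\phi(t)\Theta\|^2 .
\]
Applying \eqref{sub} to $\phi\Theta$, we find that $\|\eta\phi(t)\Theta\|\to0$. On the other hand, $\|\eta\phi(t)\Theta^\perp\|_\op^2\le3M_0\eps^3$.

Let $\zeta\in C_c^\infty(\R^3)$. As $\eta$ is arbitrary, \eqref{point} shows that
\[
\Big(\Big|\int\zeta\,\tau_y\phi\,dy\Big|-\sqrt{3M_0}\,\|\zeta\|\Big)_+\to0\quad\text{in }L^2_\loc(\R^3),\text{ for each }t\in I .
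\]
By dominated convergence in $t$ and \eqref{husimi}, $g_\sigma/\omega\le3(2\pi)^{-3}M_0\le M_0$. This proves (d). \qed

\section{Compatibility and sharpness of the assumptions}\label{s:data}

This section is not used in the proof of Theorem \ref{main}.

\begin{prop}\label{data}
Every classical solution admits data satisfying \ref{A1} and $\cG[\Phi_\pm](0)\le C\eps^3$. If $F(0)=0$ and $f_-(0,x,p)=f_+(0,x,-p)$, the data can be chosen with $\mathscr A^\eps=\mathscr E^\eps=0$ and supported in a fixed ball.
\end{prop}

\begin{proof}
Since $B(0)$ is divergence free, we can choose $\mathscr A^\eps\in C_c^\infty$ with $-\nabla\times\mathscr A^\eps\to B(0)$ in $L^2$. By slowing down the approximation, we may assume $\|\nabla\mathscr A^\eps\|_{L^\infty}\le\eps^{-1/4}$. Let $\ell=\sqrt\eps$, and let $x_m=\ell m$ and $p_n=2\pi\ell n$ for $m,n\in\mathbb Z^3$. Fix a real $\eta\in C_c^\infty((0,1)^3)$ with $\int\eta^2=1$. The components of the data are
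\[
\varphi_{\sigma mn}=\Big((2\pi\ell)^3\frac{f_\sigma(0,x_m,p_n)}{\omega(p_n)}\Big)^{1/2}\eta\Big(\frac{x-x_m}\ell\Big)e^{i(\sigma p_n-\mathscr A^\eps(x_m))\cdot x/\eps},\qquad\pi_{\sigma mn}=-i\sigma\omega(p_n)\varphi_{\sigma mn}.
\]
Only finitely many of them are nonzero.

The difference $D\varphi_{\sigma mn}-i\sigma p_n\varphi_{\sigma mn}$ has the same form as $\varphi_{\sigma mn}$, with $\eta$ replaced by a function of size $O(\eps^{1/4})$ that does not depend on $n$. Different values of $m$ give disjoint supports, and the functions $e^{ip_n\cdot x/\eps}$ are orthogonal on cubes of side $\ell$. Hence $\cG[\Phi_\sigma](0)\le C\ell^6=C\eps^3$.

For bounded $y$, we have $\tau_y\varphi_{\sigma mn}=e^{i\sigma p_n\cdot y}\varphi_{\sigma mn}$ up to an error of the same kind, except on a set of relative measure $O(\ell)$. The convergence of $f^\eps_\sigma(0)$ and of $\cK[\Phi](0)$ thus reduces to the convergence of Riemann sums.

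The charge density $n^\eps=\sum\sigma\omega(p_n)|\varphi_{\sigma mn}|^2$ is smooth, uniformly bounded and supported in a fixed ball. It converges weakly to $\nabla\cdot E(0)$, hence strongly in $\dot H^{-1}$. We take for $\mathscr E^\eps$ the sum of $\nabla\Delta^{-1}n^\eps$ and a mollification of the divergence free part of $E(0)$. In the symmetric case, we take $\mathscr A^\eps=0$ and we have $n^\eps=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
If $(\Phi',\bA')$ solves \eqref{KGM} with parameter $\eps'$, then $(q^{-1}\Phi'(\bx/q),\bA'(\bx/q))$ solves it with parameter $\eps=q\eps'$. All energies are multiplied by $q$.

Choose $0\le f^1\in C_c^\infty(\R^6)$ with $\int vf^1dp\not\equiv0$. Let $(f^1_\pm,F^1)$ be the local classical solution with data $f^1(x,\pm p)$ and zero field. Since $\partial_tE^1(0)\not\equiv0$, we have $\|F^1(s)\|>0$ for some $s>0$. Let $(\Phi',\bA')$ be generated by the symmetric data of Proposition \ref{data}. By Theorem \ref{main}, $\|F'(s)\|\ge c>0$ for small $\eps'$. On $[0,s]$, this solution is supported in a fixed ball.

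Take $q=\max(\eps^{1/2},\Lambda_\eps^{-1/3})$ and $\eps'=\eps/q$. Both tend to $0$. Fix $0\le\varrho\in C_c^\infty(\R^3)$ with $\int\varrho=1$. Choose points $x_j$ in a fixed ball, at mutual distances at least $c\,q^{1/3}$, such that $q\sum_j\delta_{x_j}\rightharpoonup\varrho\,dx$. Put a rescaled copy of the data of $\Phi'$ at each $x_j$, with separate components for each copy. The initial field is zero, and
\[
\cG[\Phi_\pm](0)\le Cq\,\eps'^3=Cq^{-2}\eps^3\le\Lambda_\eps\eps^3\quad\text{for small }\eps .
\]
The copy at $x_j$ contributes $q\iint\psi(x_j+qx,p)\,\sigma W[\Phi'_\sigma](0,x,\sigma p)$ to $\iint\psi f^\eps_\sigma(0)$. So \ref{A1} holds for the classical solution with data
\[
f_\sigma(0,x,p)=\varrho(x)\int f^1(x',\sigma p)\,dx',\qquad F(0)=0 .
\]
Until time $qs$ the copies have disjoint supports, so their superposition is the exact solution. Hence $\liminf\|F^\eps(qs)\|\ge c$, whereas $\|F(qs)\|\to0$.

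For $N_\pm=1$, take $q=\eps$ and $\eps'=1$. Choose $\varphi$ with $\hat\varphi\in C_c^\infty$ and $\Im(\bar\varphi\nabla\varphi)\not\equiv0$, where now $\hat\varphi(p)=\int\varphi e^{-ip\cdot x}dx$. Consider the data $\varphi_\pm=\varphi$ and $\pi_\pm=\mp i\sqrt{1-\Delta}\,\varphi$, with zero potential and zero field. The charge density vanishes and the current does not, so again $\|F'(s)\|>0$ for some $s>0$.

Multiply these data by $\psi_0(\sqrt\eps\,x)$, rescale them, and put one copy at each $x_j$, all in the same two components. The supports have radius $O(\eps^{1/2})$ and mutual distances at least $c\,\eps^{1/3}$. Cross terms in the Wigner function involve $|y|\ge c\,\eps^{-2/3}$ and vanish in the limit. Thus \ref{A1} holds with $f_\sigma(0)=(2\pi)^{-3}\varrho(x)\,\omega|\hat\varphi(\sigma p)|^2$ and $F(0)=0$. By finite speed of propagation, $\liminf\|F^\eps(\eps s)\|\ge\|F'(s)\|>0$.
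\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

It is enough to prove the conclusions along a subsequence of any given sequence $\eps\to0$. By \ref{A1},
\[
\cE^\eps\to\cE:=\sum_\sigma\iint\omega f_\sigma(0)+\tfrac12\|F(0)\|^2 .
\]

\subsection{Construction of a dissipative solution}

The current $\bJ^\eps$ is bounded in $L^\infty_tL^1_x$. By the Maxwell equations, we may assume that $F^\eps(t)\rightharpoonup\tilde F(t)$ weakly in $L^2$, uniformly on $I$. In particular $\tilde F(0)=F(0)$.

For each integer $M>2M_0$, Proposition \ref{select} splits $\Phi_\sigma$ into an $M$-diffuse part $\phi^M_\sigma$ and a remainder. Let $\Psi^M$ be the pair of remainders. By a diagonal argument, Proposition \ref{limit} applies to all the $\phi^M_\sigma$ along one subsequence. For $\phi^M_\sigma$, call $g^M_\sigma$ the limit density of sign $\sigma$, and call $\bar g^M_\sigma$ the one of sign $-\sigma$. Put
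\[
\fD_M(t)=\cE-\tfrac12\|\tilde F(t)\|^2-\sum_\sigma\iint\omega g^M_\sigma(t).
\]
If $t_\eps\to t$, the conservation of energy and (c) give
\begin{equation}\label{balance}
\limsup_{\eps\to0}\Big(\tfrac12\|F^\eps(t_\eps)\|^2-\tfrac12\|\tilde F(t)\|^2+\cK[\Psi^M](t_\eps)\Big)+\sum_\sigma\iint\omega\bar g^M_\sigma(t)\le\fD_M(t).
\end{equation}
By weak lower semicontinuity of the field energy, $\fD_M\ge0$.

The current of $\Psi^M$ has $L^1$ norm at most $\cK[\Psi^M]$, and that of $\bar g^M_\sigma$ has $L^1$ norm at most $\iint\omega\bar g_\sigma^M$. We pass to the limit in the Maxwell equations, using (a) at $\by=0$, \eqref{balance} and Fatou's lemma. It follows that $(g^M_\pm,\tilde F)$ satisfies point iii) of Definition \ref{diss} with defect $\fD_M$.

By (d), $g^M_\sigma\le M_0\omega$ for all $M$. By the Vlasov equation, the $g^M_\sigma$ are then weakly equicontinuous in time. Along a subsequence $M\to\infty$, they converge weakly to some $g_\sigma$, uniformly on $[0,T]$. The Vlasov equation is linear and $\tilde F$ is fixed, so it passes to the limit. Thanks to the energy bound, so do the continuity equation and $j[g^M]$. Also $\limsup_M\fD_M\le\fD$, by lower semicontinuity. Hence $(g_\pm,\tilde F)$ is a dissipative solution with energy $\cE$.

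It remains to identify its initial data. For $0\le\psi\in C_c^\infty(\R^6)$, condition \ref{A1}, point (c) and Proposition \ref{select} give
\[
\iint\psi g^M_\sigma(0)\ge\iint\psi f_\sigma(0)-C_\psi M^{-1/2}.
\]
So $g_\sigma(0)\ge f_\sigma(0)$. Since $\fD(0)\ge0$, this forces $g_\sigma(0)=f_\sigma(0)$ and $\fD(0)=0$. Proposition \ref{WS} now gives
\[
g_\sigma=f_\sigma,\qquad\tilde F=F,\qquad\fD=0\qquad\text{on }[0,T].
\]

\subsection{Convergence at every time}

Choose $\psi\in C_c^\infty(\R^6)$ with $0\le\psi\le\omega$ and $\psi=\omega$ on the support of $f_\pm$. Then
\[
0\le\fD_M\le\sum_\sigma\iint\psi\,(f_\sigma-g^M_\sigma)\to0\quad\text{uniformly on }[0,T].
\]
Let $t_\eps\to t$ in $[0,T]$. Letting $M\to\infty$ in \eqref{balance}, we get $\|F^\eps(t_\eps)\|\to\|F(t)\|$. So $F^\eps(t_\eps)\to F(t)$ strongly in $L^2$. The same inequality gives
\begin{equation}\label{rest}
\lim_{M\to\infty}\Big(\limsup_{\eps\to0}\sup_{[0,T]}\cK[\Psi^M]+\sup_{[0,T]}\sum_\sigma\iint\omega\bar g^M_\sigma\Big)=0 .
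\end{equation}
With (c), this gives $f^\eps_\sigma(t_\eps)\to f_\sigma(t)$ and $\liminf\cK[\Phi_\sigma](t_\eps)\ge\iint\omega f_\sigma(t)$. The sum of the two matter energies converges by the conservation of energy, so each of them converges. This proves i).

\subsection{Strong convergence of the density and the current}

By \eqref{rest}, statement (a) holds on $(0,T)\times\R^3$ for $\Phi$ itself, with $g=f$. Let $\eta\in C_c^\infty((0,T)\times\R^3;[0,1])$, and consider the vectors
\[
V=\big(\Phi,(\bD_\alpha\Phi)_\alpha\big),\qquad V_h=\big(\Phi,(h^{-1}(\tau_{h\mathbf e_\alpha}\Phi-\Phi))_\alpha\big).
\]
Put $e=2\sum_\sigma\int\omega f_\sigma dp$, and integrate over $[0,T]\times\R^3$. By i), $\int|V|^2\to\int e$. Let $\eps\to0$ and then $h\to0$. By (a) and dominated convergence,
\[
\Re\int\eta\langle V_h,V\rangle\to\int\eta e,\qquad\int\eta^2|V_h|^2\to\int\eta^2e .
\]
Therefore $\int|V-\eta V_h|^2\to\int(1-\eta)^2e$, which is as small as we wish.

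It follows that $\rho^\eps$ and $\bJ^\eps_\alpha$ are arbitrarily close in $L^1$ to $\eta^2Q[\Phi,\Phi](\cdot,0)$ and $\eta^2h^{-1}\Im Q[\Phi,\Phi](\cdot,h\mathbf e_\alpha)$. These two functions converge in $L^1$ by (a). So $\rho^\eps$ and $\bJ^\eps$ converge in $L^1$, and (a) at $\by=0$ identifies their limits. This proves ii). \qed

\begin{proof}[Proof of Corollary \ref{global}]
We only have to check that the solution of \cite{OAI} has $F$ and $\nabla F$ bounded on $[0,T]\times\R^3$. Suppose that $f_+$ is supported in $|x|\le R$ on $[0,T]$. For $|x|>R+T$, the field solves the free wave equation in the backward light cone, and Kirchhoff's formula gives the bounds. The remaining region is compact, and $F$ is smooth there.
\end{proof}

\section{The monokinetic case}\label{s:mono}

We prove Theorem \ref{mono}. The first step is a short version of the modulated stress-energy argument of \cite{Sa}. The second step replaces the compactness argument of that paper.

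\emph{Step 1: propagation.} The energy $\cE^\eps$ is bounded, so $\|\Phi(t)\|\le C$. Put
\[
\tilde\bD=\bD-i\bU,\qquad\xi_\alpha=\tilde\bD_\alpha\Phi,\qquad\Xi=F^\eps-F,\qquad Y_\alpha=\Im\langle\xi_\alpha,\Phi\rangle=\bJ^\eps_\alpha-\rho^\eps\bU_\alpha,\qquad d=\partial_\alpha\bU^\alpha .
\]
Equations \eqref{KGM} and \eqref{REM} give
\begin{equation}\label{xi}
\tilde\bD^\alpha\xi_\alpha=-2i\bU^\alpha\xi_\alpha-i\eps d\,\Phi,\qquad\bU^\beta[\tilde\bD_\alpha,\tilde\bD_\beta]=i\eps\,\Xi_{\alpha\beta}\bU^\beta .
\end{equation}
With $\mathsf g$ the Minkowski metric, the modulated stress-energy tensor is
\[
h_{\alpha\beta}=\Re\langle\xi_\alpha,\xi_\beta\rangle-\tfrac12\mathsf g_{\alpha\beta}\langle\xi^\gamma,\xi_\gamma\rangle+\Xi_{\alpha\gamma}\Xi_\beta{}^\gamma-\tfrac14\mathsf g_{\alpha\beta}\Xi_{\gamma\delta}\Xi^{\gamma\delta}.
\]
By \eqref{xi}, the matter part contributes $-d\,\bU^\alpha Y_\alpha+\Xi_{\alpha\beta}Y^\alpha\bU^\beta$ to $\bU^\beta\partial^\alpha h_{\alpha\beta}$. By the Maxwell equations, the field part contributes $-\Xi_{\alpha\beta}Y^\alpha\bU^\beta$. Pairing the first equation of \eqref{xi} with $\Phi$ gives
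\[
2\bU^\alpha Y_\alpha=\eps\,\partial^\alpha\Re\langle\xi_\alpha,\Phi\rangle-\langle\xi^\alpha,\xi_\alpha\rangle .
\]
So the vector $P_\alpha=h_{\alpha\beta}\bU^\beta+\frac\eps2d\,\Re\langle\xi_\alpha,\Phi\rangle$ satisfies $|\partial^\alpha P_\alpha|\le C(h_{00}+\eps^2|\Phi|^2)$.

Now $\int h_{00}\,dx=H^\eps$. Moreover $h_{0\beta}\bU^\beta\ge(\bU^0-|U|)h_{00}\ge c\,h_{00}$. Hence $\int P_0\,dx+C\eps^2$ is comparable to $H^\eps+\eps^2$ for $C$ large. Gronwall's lemma gives $H^\eps(t)\le C\bar H$, where $\bar H=H^\eps(0)+\eps^2$.

\emph{Step 2: the density.} Put $n^\eps=\rho^\eps\bU^0$. Since $\eps\nabla\rho^\eps=2\Re\langle\xi,\Phi\rangle$, we have
\[
\|Y\|_{L^1}\le C\sqrt{\bar H},\qquad\|n^\eps\|_{W^{1,1}}\le C\sqrt{\bar H}/\eps .
\]
Let $\tilde n$ solve $\partial_t\tilde n+\nabla\cdot(\tilde n\,U/\bU^0)=0$ with $\tilde n(0)=n^\eps(0)$. Since $\bU\in C^2_b$, it satisfies the same $W^{1,1}$ bound. The function $\rho\bU^0$ solves the same equation, so
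\[
\|\tilde n-\rho\bU^0\|_{L^1}\le C\|\rho^\eps(0)-\rho(0)\|_{L^1}.
\]
Test the conservation law $\partial_\alpha(\rho^\eps\bU^\alpha+Y^\alpha)=0$ against a Lipschitz function transported by $\bU$ and equal to $\psi$ at time $t$. This gives
\[
\Big|\int\psi\,(n^\eps-\tilde n)(t)\,dx\Big|\le C\|\psi\|_{W^{1,\infty}}\sqrt{\bar H}.
\]
We mollify $n^\eps-\tilde n$ at a scale $\delta\le1$ and use the two $W^{1,1}$ bounds. We get
\[
\|n^\eps-\tilde n\|_{L^1}\le C\sqrt{\bar H}\,\big(\delta^{-1}+\delta/\eps\big).
\]
The choice $\delta=\sqrt\eps$ gives the estimate for $\rho^\eps-\rho$. The other two estimates follow from $\bJ^\eps=\rho^\eps\bU+Y$ and $|\sqrt{\rho^\eps}-\sqrt\rho|^2\le|\rho^\eps-\rho|$. \qed

\section{Conclusion}\label{s:concl}

For mixed states with occupation numbers $O(\eps^3)$, the semi-classical limit of mKGM is the relativistic Vlasov-Maxwell system, on the whole lifespan of its classical solution. No larger bound on the occupation numbers implies this conclusion. The following questions are not settled here.
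\begin{itemize}
\item Theorem \ref{main} is proved by compactness and gives no rate.
\item The counterexamples of Theorem \ref{sharp} use both species, and they violate the convergence in an initial layer. We do not know whether \ref{A2} can be dropped for one species, nor what the limit of these examples is at later times.
\item Theorem \ref{sharp} excludes a statement for all data of bounded rank. It does not exclude convergence for particular non-monokinetic pure states, such as random ones.
\item Particles and antiparticles are initially carried by different components of $\Phi$. Coherent superpositions of the two within one mode are not covered.
\end{itemize}

\end{document}
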